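\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem*{que}{Question}

\renewcommand\AA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\HH{\mathbb{H}}
\newcommand\KK{\mathbb{K}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\frg{\mathfrak{g}}
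\newcommand\frH{\mathfrak{H}}
\newcommand\frm{\mathfrak{m}}
\newcommand\frp{\mathfrak{p}}
\newcommand\eps{\varepsilon}
\newcommand\rO{\mathrm{O}}
\newcommand\rU{\mathrm{U}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Mp{\mathrm{Mp}}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\Nm{\mathrm{N}}
\newcommand\res{\operatorname{res}}

\begin{document}

\title[Rigid hyperbolic manifolds]{Rigid hyperbolic manifolds in all large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every sufficiently large dimension $n$, even or odd, there is a closed hyperbolic manifold whose flat conformal structure cannot be deformed. More generally, its fundamental group is locally rigid in $\rO(n,2)$ and in the groups $\rO(N,1)$, $\rU(N,1)$, $\Sp(N,1)$ for all $N\geq n$. These manifolds have exponentially many independent infinitesimal deformations, and the theorem is deduced from a result on cup products which shows that every one of them is obstructed. For even $n$ we obtain locally rigid compact quotients of $\SO(n,2)/\rU(n/2,1)$.
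\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{The rigidity problem}
Let $Y=\Gamma\backslash\HH^n$ be a closed orientable hyperbolic manifold of dimension $n\geq3$. We say that $\Gamma$ is {\it locally rigid} in a Lie group containing $\SO_0(n,1)$ if every homomorphism close to the inclusion is conjugate to it. By a theorem of Calabi and Weil, $\Gamma$ is locally rigid in $\rO(n,1)$. In larger groups it may well deform. Deformations in $\rO(n+1,1)$ correspond to flat conformal structures on $Y$, those in $\rO(n,2)$ to anti-de Sitter structures on $Y\times\RR$, and those in $\PGL(n+1,\RR)$ to projective structures on $Y$.

Johnson and Millson \cite{JM} studied the deformations obtained by {\it bending} along embedded totally geodesic hypersurfaces. These exist on a finite cover of every arithmetic hyperbolic manifold defined by a quadratic form. In the other direction, conformally rigid closed $3$-manifolds were found by Kapovich \cite{Kap}, Scannell \cite{Sc} and Francaviglia and Porti \cite{FP}; see \cite{CLT,HP} for the projective case. These examples come from Dehn surgery or from explicit computation, and neither is available in high dimension.

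\begin{que}
{\it Are there conformally rigid closed hyperbolic manifolds of high dimension?}
\end{que}

We know of no published example with $n\geq5$. Our main result answers the question in all but finitely many dimensions.

\begin{theorem}\label{main}
There is an integer $n_0$ such that for every $n\geq n_0$ there is a closed orientable hyperbolic manifold $Y=\Gamma\backslash\HH^n$ with the following properties.
\begin{enumerate}
\item The group $\Gamma$ is locally rigid in $\rO(N,1)$, $\rU(N,1)$ and $\Sp(N,1)$ for all $N\geq n$, in $\rO(n,N)$ for all $N\geq1$, in $\rO(n+2,\CC)$ and in $\PGL(n+1,\RR)$.
\item We have $\dim H^1(\Gamma,\RR^{n,1})\geq2^n$.
\end{enumerate}
In particular the flat conformal structure of $Y$ is locally rigid but not infinitesimally rigid.
\end{theorem}

All the embeddings of $\SO_0(n,1)$ in (1) are the standard ones.

\begin{remark}
We have not computed $n_0$, and the proof says nothing about $4\leq n<n_0$.
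\end{remark}

When $n$ is even, $\SO_0(n,1)$ acts properly and cocompactly on the pseudo-Riemannian symmetric space $\SO(n,2)/\rU(n/2,1)$, see \cite{Ko89}. The deformation theory of such compact quotients was begun by Kobayashi \cite{Ko98}, and Kassel \cite{Kas} showed by bending that some quotients of this space deform to Zariski dense ones. We get the opposite behaviour.

\begin{corollary}\label{CK}
For every even $n\geq n_0$, the space $\SO(n,2)/\rU(n/2,1)$ has a compact quotient manifold whose holonomy is locally rigid in $\SO(n,2)$.
\end{corollary}

\subsection{From deformations to cup products}
We have $\mathfrak{so}(n+1,1)=\wedge^2\RR^{n,1}\oplus\RR^{n,1}$ as $\Gamma$-modules. So infinitesimal conformal deformations are classes $c\in H^1(Y,\RR^{n,1})$, and the first obstruction to integrating $c$ is its square $c\wedge c\in H^2(Y,\wedge^2\RR^{n,1})$. Theorem \ref{main} will follow from the next result, which says that this quadratic map is definite.

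\begin{theorem}\label{cup}
Let $Y$ be the manifold constructed in Section \ref{S3}, with $n$ large. Let $c_1,\ldots,c_j\in H^1(Y,\RR^{n,1}\otimes\CC)$, and assume either that all the $c_i$ are real or that $j=1$. If $\sum_i c_i\wedge c_i=0$, then all the $c_i$ are zero.
\end{theorem}

\subsection{Special cycles and modular forms}
Our manifolds are arithmetic. By a theorem of Bergeron, Millson and Moeglin \cite{BMM}, every class $c$ is a combination of immersed totally geodesic hypersurfaces. As in \cite{JM}, the class $c\wedge c$ is then a combination of their intersections. The difficulty is that these intersections satisfy many linear relations. Funke and Millson \cite{FM}, extending work of Kudla and Millson \cite{KM}, showed that they are the Fourier coefficients of a modular form of genus two and weight about $n/2$. We prove that, on a suitable part of the cohomology, there are no further relations. The cup product thereby becomes dual to the restriction of modular forms from genus two to the diagonal. We keep the level fixed while $n$ grows, so that Serre's vanishing theorem applies to this restriction.

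The group $\Gamma$ has to be chosen with some care. It must be torsion free, and no totally geodesic hypersurface may be embedded. Principal congruence subgroups are unsuitable, since the mirror of a reflection normalizing $\Gamma$ is embedded. Even dimensions present two further problems. First, the quadratic space then has odd dimension, and a group of odd order acting semisimply on its reduction modulo a prime fixes a vector. We therefore use two primes, and allow torsion at each of them, but of incompatible shapes. Second, because of the prime $2$, some hypersurfaces are never orthogonal to their translates. For these we need an inequality which depends on the arithmetic of $\QQ(\sqrt5)$.

\begin{remark}
The theorem of \cite{BMM} is the only place where Arthur's endoscopic classification \cite{Ar} enters. Through it our results depend on the stabilization of the twisted trace formula \cite{MW}, which takes the twisted weighted fundamental lemma as an input.
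\end{remark}

\subsection{Outline}
In Section \ref{S3} we construct the manifolds, and in Section \ref{S4} we recall what we need about special cycles. Section \ref{S5} contains an estimate in the finite Weil representation. We use the theta correspondence in Section \ref{S6} to determine the relations among special cycles. In Section \ref{S7} we prove two interpolation results for modular forms of large weight. The theorems are proved in Section \ref{S8}.

\section{Notations and conventions}

\subsection{The field}
Let $F=\QQ(\sqrt5)\subset\RR$, $\eps=(1+\sqrt5)/2$ and $\cO=\ZZ[\eps]$. We write $\sigma_1=\mathrm{id}$ and $\sigma_2$ for the real embeddings, $\Nm$ for the norm, and $\AA$, $\AA_f$ for the adeles and finite adeles of $F$. Every nonzero ideal of $\cO$ has a totally positive generator, and $2$, $3$, $7$ are inert. We fix the character $\psi$ of $\AA/F$ with $\psi_\infty(x)=\exp(2\pi i\operatorname{Tr}(x/(\eps\sqrt5)))$. It has conductor $\cO_v$ at every finite place $v$.

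\subsection{Quadratic spaces}
For a quadratic form $q$ we put $(x,y)=q(x+y)-q(x)-q(y)$. For $x=(x_1,\ldots,x_g)$ we put $Q(x)=\frac12((x_i,x_j))$. We write $T[u]={}^tuTu$. If $U$ is a quadratic space over a finite field, $\Omega(U)$ is the spinor kernel in $\SO(U)$. Spaces of functions carry their $L^2$ norms.

Throughout, $m=n+1$ and $g\in\{1,2\}$. We shall fix a prime $p$ independent of $m$, and $m$ is always assumed to be large in terms of $p$.

\section{The manifolds}\label{S3}

In this section we define $\Gamma$, show that it is torsion free, and describe its orbits on vectors.

\subsection{The lattice}
Let $(L,q)$ be the quadratic $\cO$-lattice of rank $m$ of the form
$$L=E_8^{\oplus a}\oplus E_8(\delta)\oplus A_2^{\oplus a'}\oplus L_0,\qquad 0\leq a'\leq3 .$$
Here $E_8$ and $A_2$ are the root lattices tensored with $\cO$, with $q=1$ on roots, $E_8(\delta)$ is $E_8$ with $q$ multiplied by $\delta$, and
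$$(L_0,\delta)=\begin{cases}(-\eps x^2,\ 3)&\text{if $m$ is odd},\\ (x^2+xy+(1-\eps)y^2,\ 57)&\text{if $m$ is even}.\end{cases}$$
The binary form has discriminant $4\eps-3$, of norm $-19$. The space $V=L\otimes F$ has signature $(n,1)$ at $\sigma_1$ and is positive definite at $\sigma_2$. We put $V_\RR=V\otimes_{\sigma_1}\RR=\RR^{n,1}$.

The discriminant form $D=L^\vee/L$ depends only on $m$ modulo $8$. Its nonzero local components are as follows.
\begin{itemize}
\item If $v\mid\delta$, then $D_v$ is a non-degenerate quadratic space of dimension at least $8$ over the residue field.
\item If $m$ is odd, then $D_2\cong\cO/2\cO$, with the form $z\mapsto-\eps z^2/4$ modulo $\cO_2$. Its four elements have distinct norms.
\end{itemize}
We fix a prime $p\equiv1\pmod{20}$ such that, for each of the eight forms $D$,
\begin{equation}\label{plarge}
p^{11}>1728\,|D|^2 .
\end{equation}
It splits in $F$ as $\frp_1\frp_2$.

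\subsection{The level structure}
Write $m=3r_1+5k_1$ with $k_1\in\{4,5,6\}$, and put $(r_2,k_2)=(r_1-5,k_1+3)$. The quadratic space $U_{\frp_i}=L/\frp_iL$ over $\FF_p$ has an orthogonal decomposition
\begin{equation}\label{blocks}
U_{\frp_i}=U_i'\oplus U_i'' .
\end{equation}
Here $U_i'$ is a quadratic space of dimension $3$ over $\FF_{p^{r_i}}$, $U_i''$ is one of dimension $5$ over $\FF_{p^{k_i}}$, and both are regarded as spaces over $\FF_p$ by means of the trace. Indeed, only the discriminant has to be matched, and it is changed by scaling $U'_i$ by a non-square. We put
$$H_{\frp_i}=\Omega_3(\FF_{p^{r_i}})\times\Omega_5(\FF_{p^{k_i}}).$$
This group is perfect, so it lies in $\Omega(U_{\frp_i})$.

\begin{lemma}\label{mixing}
Let $\frp\in\{\frp_1,\frp_2\}$ and let $x,y\in U_\frp$ be nonzero.
\begin{enumerate}
\item The orbit $H_\frp x$ has at least $p^{16}/3$ elements, and it contains $-x$.
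\item Suppose that $x$ and $y$ have nonzero components in a common summand of \eqref{blocks}. Then $h\mapsto(x,hy)$ takes each value in $\FF_p$ on a proportion at least $1/(2p)$ of $H_\frp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one summand, of dimension $d\in\{3,5\}$ over a field with $R$ elements. By Witt's theorem $\SO_d$ is transitive on the nonzero vectors of a given norm. There are at least $R^{d-1}-R^{(d-1)/2}$ of these, so a nonzero $\Omega_d$-orbit has at least $R^{d-1}/3$ elements. If $x$ is anisotropic, choose $x'\perp x$ of the same norm. The product of the reflections in $x$ and $x'$ lies in $\Omega_d$ and sends $x$ to $-x$. If $x$ is isotropic, use $-1$ on a hyperbolic plane containing $x$. Its spinor norm is $-1$, which is a square. This proves (1).

Let $\chi$ be a non-trivial character of $\FF_p$ and let $X,X'$ be nonzero orbits in the same summand. By the Cauchy--Schwarz inequality and Plancherel's formula, the mean of $\chi((x,x'))$ over $X\times X'$ has absolute value at most
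$$\big(R^d/(|X||X'|)\big)^{1/2}\leq3R^{1-d/2}\leq1/(2p).$$
The mean of $\chi((x,hy))$ over $H_\frp$ is the product of such a mean and a number of absolute value at most $1$. Fourier inversion on $\FF_p$ gives (2).
\end{proof}

\subsection{The groups}
Let $G=\Spin(V)$. For $S\subset\{\frp_1,\frp_2\}$ let $\lambda_S$ be a totally positive generator of $\prod_{\frp\in S}\frp$. Let $K_S\subset G(\AA_f)$ consist of the elements which preserve $L$ and act on $U_\frp$ through $H_\frp$ for every $\frp\in S$. It is a product of local groups, and it acts on
$$L^\vee/\lambda_SL=D\times\prod_{\frp\in S}U_\frp$$
through a group containing $\prod_{v\mid\delta}\Omega(D_v)\times\prod_{\frp\in S}H_\frp$. Let $\Gamma_S$ be the image of $G(F)\cap K_S$ in $\SO_0(n,1)$. For $S=\{\frp_1,\frp_2\}$ we simply write $K$ and $\Gamma$, and we put $Y=\Gamma\backslash\HH^n$.

\begin{proposition}
The space $Y$ is a closed orientable hyperbolic manifold.
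\end{proposition}

\begin{proof}
Since $V$ is anisotropic, $\Gamma$ is cocompact. Suppose that $\gamma\in\Gamma$ has prime order $\ell$. If $\ell=p$, then $(\gamma-1)^5\equiv0$ modulo $\frp_1$. So $(\zeta-1)^5$ is divisible by $\frp_1$ for a primitive $p$-th root of unity $\zeta$. This is impossible because $p-1>5$.

If $\ell\neq p$, the rank of $\gamma-1$ is unchanged by reduction modulo $\frp_1$ or $\frp_2$. For a semisimple element $h$ of a special orthogonal group, the rank of $h-1$ is even. Hence half the rank of $\gamma-1$ lies in $\{0,r_i\}+\{0,k_i,2k_i\}$ for $i=1$ and for $i=2$. With $r=r_1$ and $k=k_1$, it therefore lies in both of the sets
$$\{k,\,2k,\,r,\,r+k,\,r+2k\},\qquad\{k+3,\,2k+6,\,r-5,\,r+k-2,\,r+2k+1\}.$$
These are disjoint for $k\in\{4,5,6\}$ and $r$ large.
\end{proof}

\begin{lemma}\label{orbits}
Let $x\in L^\vee$ be primitive, with $q(x)$ totally positive. Then $\Gamma_Sx$ is the set of primitive $y\in L^\vee$ such that $q(y)=q(x)$ and such that the class of $y$ in $L^\vee/\lambda_SL$ lies in the $K_S$-orbit of that of $x$. In particular $-x\in\Gamma x$.
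\end{lemma}

\begin{proof}
Let $y$ be such a vector. We first show that $y\in K_Sx$. This is a local question, and we may assume that $y\equiv x$ modulo $\lambda_SL_v$. If $v\notin S$, then $L_v$ splits two hyperbolic planes. By Eichler's criterion (see \cite[\S3]{GHS}; the proof works over any principal ideal domain) a product of Eichler transvections of $L_v$ sends $x$ to $y$, and these lift to $G(F_v)$. If $v\in S$, the orbit map from $\Spin(L_v)$ to the scheme of primitive vectors of norm $q(x)$ is smooth. By Hensel's lemma an element congruent to $1$ sends $x$ to $y$.

By Witt's theorem, and since we may adjust spinor norms in $\SO(x^\perp)$, we also have $y\in G(F)x$. Strong approximation for $\Spin(x^\perp)$, which is non-compact at $\sigma_1$, now gives $y\in\Gamma_Sx$.

The last assertion follows from Lemma \ref{mixing}(1), because $D_2$ has exponent at most $2$ and $\Omega(D_v)$ is transitive on the nonzero vectors of a given norm for $v\mid\delta$.
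\end{proof}

\section{Special cycles}\label{S4}

\subsection{Definition}
Let $x\in V^g$ with $Q(x)$ totally positive definite. The subspace $\HH_x\subset\HH^n$ orthogonal to $x$ has codimension $g$ and is co-oriented by $x_1,\ldots,x_g$. Its quotient $Y_x$ by the stabilizer $\Gamma_x$ of $x$ is a closed manifold immersed in $Y$. A vector $e$ fixed by $\Gamma_x$ in a representation $E$ of $\Gamma$ gives a cycle with coefficients, and by duality a class $[Y_x\otimes e]\in H^g(Y,E)$.

For a $K$-invariant Schwartz function $\varphi\in\cS(V(\AA_f)^g)$ and a totally positive definite $T\in\Sym_g(F)$, the {\it special cycle} is the finite sum
$$Z(T,\varphi)=\sum_{\substack{x\in\Gamma\backslash V^g\\Q(x)=T}}\varphi(x)\,[Y_x\otimes x_1\wedge\cdots\wedge x_g]\ \in H^g(Y,\wedge^gV_\RR\otimes\CC).$$
Replacing $x$ by $xu$ multiplies the coefficient by $\det u$ and the co-orientation by its sign. Hence
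\begin{equation}\label{GLcycle}
Z(T[u],\varphi)=|\det u|\,Z(T,\varphi(\cdot\,u))\qquad(u\in\GL_g(F)).
\end{equation}

\begin{lemma}\label{product}
We have
$$Z(t,\varphi)\wedge Z(t',\varphi')=\sum_bZ\left(\begin{pmatrix}t&b\\b&t'\end{pmatrix},\varphi\otimes\varphi'\right),$$
where the sum is over the $b\in F$ for which the matrix is totally positive definite.
\end{lemma}

\begin{proof}
The class $Z(t,\varphi)$ is represented by $\sum_{q(x)=t}\varphi(x)\,\eta_x\otimes x$, where $\eta_x$ is a Thom form of $\HH_x$ built from the signed distance. The hyperplanes which occur form a locally finite family and $\Gamma$ is cocompact. So we may take the supports thin enough that $\eta_x\wedge\eta_{x'}=0$ whenever $\HH_x$ and $\HH_{x'}$ are disjoint. If the two hyperplanes coincide, then $x\wedge x'=0$. In the remaining case $Q(x,x')$ is totally positive definite, and $\eta_x\wedge\eta_{x'}$ is a Thom form of $\HH_{(x,x')}$.
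\end{proof}

Let $E_k$ be the space of traceless tensors in $\Sym^kV_\RR$, and let $x^{[k]}$ be the projection of $x^k$ to $E_k$. The following is the degree one case, for hyperbolic manifolds, of the main theorem with coefficients of \cite{BMM}.

\begin{theorem}[Bergeron--Millson--Moeglin]\label{span}
Let $Y$ be a closed congruence hyperbolic manifold of dimension $n\geq4$ attached to a quadratic space $V$ over a totally real field. Then $H^1(Y,E_k)$ is spanned by the classes $[Y_x\otimes x^{[k]}]$, where $x\in V$ and $q(x)$ is totally positive.
\end{theorem}

\begin{corollary}\label{even}
For our manifold $Y$ we have $H^1(Y,\Sym^2V_\RR)=0$ and $H^1(Y,\RR)=0$.
\end{corollary}

\begin{proof}
We have $\Sym^2V_\RR=E_2\oplus E_0$. For even $k$, the class $[Y_x\otimes x^{[k]}]$ changes sign when $x$ is replaced by $-x$. But it depends only on $\Gamma x$, and $-x\in\Gamma x$ by Lemma \ref{orbits}.
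\end{proof}

\section{The finite Weil representation}\label{S5}

In this section we single out spaces of Schwartz functions whose cycles span $H^1(Y,V_\RR)$, and we show that they behave well under tensor products.

\subsection{Degenerate functions}
Fix $\frp\in\{\frp_1,\frp_2\}$ and write $U=U_\frp$, $H=H_\frp$. The space $\CC[U^g]$ of functions on $U^g$ is the Schr\"odinger model for the Heisenberg group of $U\otimes\FF_p^{2g}$. It carries the Weil representation of $\Sp_{2g}(\FF_p)$, which commutes with $\rO(U)$. For an isotropic subspace $\ell\subset\FF_p^{2g}$ let $W_\ell$ be the space of vectors fixed by $U\otimes\ell$, and let $P_\ell$ be the orthogonal projection onto it. We have $\gamma W_\ell=W_{\gamma\ell}$ for $\gamma\in\Sp_{2g}(\FF_p)$. For suitable lines $\ell$, the space $W_\ell$ consists of the functions supported on $x_i=0$, or of those independent of $x_i$, or (if $g=2$) of those supported on $x_1=x_2$.

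Let $\cD^g_\frp$ be the sum of the $W_\ell$ over all lines $\ell$, and let $\cG^g_\frp$ be its orthogonal complement. This is in the spirit of the decomposition by rank in \cite{GH}. Both spaces are stable under $\Sp_{2g}(\FF_p)\times\rO(U)$, and the elements of $\cG^g_\frp$ vanish on $x_i=0$. The space $\cD^1_\frp$ is spanned by the delta function at $0$ and the functions of $q(x)$. So it consists of $\rO(U)$-invariant functions, and $\cG^1_\frp$ is stable under complex conjugation.

\begin{lemma}\label{generic}
If $\Phi\in(\cG^1_\frp)^H\otimes(\cG^1_\frp)^H$, then its projection $\Phi'$ to $\cD^2_\frp$ satisfies $\|\Phi'\|^2\leq24p^{-13}\|\Phi\|^2$.
\end{lemma}

\begin{proof}
We first claim that $\|P_\ell\Phi\|^2\leq3p^{-16}\|\Phi\|^2$ for every line $\ell$. The group $\SL_2(\FF_p)\times\SL_2(\FF_p)$ preserves our space of functions $\Phi$ and has three orbits on lines. So we may assume that $P_\ell$ is the restriction to $x_1=0$, to $x_2=0$ or to $x_1=x_2$. In the first two cases $P_\ell\Phi=0$. In the third, the claim follows from $\Phi(x,hx)=\Phi(x,x)$ and Lemma \ref{mixing}(1).

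If two lines $\ell,\ell'$ are not orthogonal, then $\|P_\ell P_{\ell'}\|=p^{-m/2}$. If they are distinct and orthogonal, then $P_\ell P_{\ell'}=P_\Lambda$, where $\Lambda=\ell+\ell'$ is Lagrangian. Let $W_\ell^0$ be the orthogonal complement of $\sum_{\Lambda\supset\ell}W_\Lambda$ in $W_\ell$, and consider the family formed by all the $W_\ell^0$ and all the $W_\Lambda$. It has $2(p+1)(p^2+1)\leq4p^3$ members, and its sum is $\cD^2_\frp$.

Two distinct members are either orthogonal or contained in $W_\ell$ and $W_{\ell'}$ for two non-orthogonal lines. So the cosine of the angle between them is at most $p^{-m/2}$. For large $m$ it follows that $\|\Phi'\|^2$ is at most twice the sum of the squared norms of the projections of $\Phi$ to the members. Each member lies in $W_\ell$ for some line $\ell$, so the claim gives the lemma.
\end{proof}

\subsection{The spaces $\cE^g_S$}
We regard functions on $(L^\vee/\lambda_SL)^g$ as elements of $\cS(V(\AA_f)^g)$. Inside
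$$\CC[D^g]\otimes\bigotimes_{\frp\in S}\cG^g_\frp$$
let $\cE^2_S$ be the space of $K$-invariant functions if $g=2$, and let $\cE^1_S$ be the space of even $K$-invariant functions if $g=1$. Projecting to $\cG^2_\frp$ at each $\frp\in S$ gives a map $\iota:\cE^1_S\otimes\cE^1_S\to\cE^2_S$. By Lemma \ref{generic},
\begin{equation}\label{iota}
\|\Phi-\iota\Phi\|^2\leq48p^{-13}\|\Phi\|^2 .
\end{equation}
In particular $\iota$ is injective.

\begin{proposition}\label{generation}
The space $H^1(Y,V_\RR)$ is spanned by the classes $Z(t,\varphi)$, where $S\subset\{\frp_1,\frp_2\}$ and $\varphi\in\cE^1_S$ is real valued.
\end{proposition}

\begin{proof}
Let $C_S$ be the span of the classes $\sum_{y\in\Gamma\backslash\Gamma_Sx}[Y_y\otimes y]$. By Theorem \ref{span} it suffices to show, by induction on $S$, that $C_S$ lies in the span of the stated classes.

Scaling $x$ only scales its class, so we may take $x$ primitive in $L^\vee$. Lemma \ref{orbits} describes $\Gamma_Sx$, and M\"obius inversion over the ideals of $\cO$ removes the condition of primitivity. Hence $C_S$ is spanned by the $Z(t,\varphi)$ with $\varphi$ a real $K_S$-invariant function on $L^\vee/\lambda_SL$. By \eqref{GLcycle} we may take $\varphi$ even.

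Decompose $\varphi$ according to $\CC[U_\frp]=\cG^1_\frp\oplus\cD^1_\frp$ at each $\frp\in S$. One component lies in $\cE^1_S$. Any other is invariant under $K_{S\smallsetminus\{\frp\}}$ for some $\frp\in S$, so its cycles lie in $C_{S\smallsetminus\{\frp\}}$.
\end{proof}

\section{Theta correspondence and relations among special cycles}\label{S6}

Until \S\ref{vv} the group $K$ may be replaced by any open subgroup, and $Y$ by the corresponding cover.

\subsection{The theta series of Funke and Millson}
Let $\omega$ be the Weil representation of the metaplectic group $\Mp_{2g}(\AA)$ on $\cS(V(\AA)^g)$. Let $\cA^g$ be the space of adelic holomorphic cusp forms on $\Mp_{2g}(\AA)$, of all levels, of scalar weight
$$\kappa=\left(\tfrac m2+1,\tfrac m2\right).$$
We write $a_T(f)$ for the Fourier coefficients of $f\in\cA^g$.

We use the main theorem of \cite{FM} for the coefficient system $\wedge^gV_\RR$. It provides a Schwartz form $\varphi_\infty$, equal to the Gaussian at $\sigma_2$, with the following properties. For $K$-invariant $\varphi$ and $h\in\Mp_{2g}(\AA)$, the series
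$$\theta(h,\varphi)=\sum_{x\in V^g}\omega(h)(\varphi_\infty\otimes\varphi)(x)$$
is a closed $g$-form on $Y$ with values in $\wedge^gV_\RR\otimes\CC$. As a function of $h$, its cohomology class is a holomorphic cusp form of weight $\kappa$. With $\varphi_\infty$ suitably normalized, the Fourier coefficients of this cusp form are the classes $Z(T,\varphi)$.

Define the theta lift on $\cS(V(\AA_f)^g)^K\otimes\overline{\cA^g}$ by
$$\Theta(\varphi\otimes\bar f)=\int_{\Sp_{2g}(F)\backslash\Mp_{2g}(\AA)}\theta(h,\varphi)\overline{f(h)}\,dh .$$
It is invariant under the diagonal action of $\Sp_{2g}(\AA_f)$. If $f$ runs through an orthonormal basis of the forms of a sufficiently deep level, then
\begin{equation}\label{expand}
Z(T,\varphi)=\sum_fa_T(f)\,[\Theta(\varphi\otimes\bar f)].
\end{equation}

We need to know that this construction is not identically zero. The argument is that of Millson and Raghunathan \cite{MR}.

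\begin{lemma}\label{nonzero}
At some level, some class $Z(T,\varphi)$ is nonzero.
\end{lemma}

\begin{proof}
Choose $x\in L^g$ and $y\in L^{n-g}$ which together span a totally positive subspace of dimension $n$, and such that $\det((x_i,y_j))_{i,j\leq g}\neq0$. Let $T=Q(x)$, and let $\varphi$ be the characteristic function of the class of $x$ modulo a highly divisible integer $M$. We intersect $Z(T,\varphi)$ with the cycle $Y_y\otimes y_1\wedge\cdots\wedge y_g$.

Suppose that $x'\equiv x$, that $Q(x')=T$, and that $\HH_{x'}$ meets $\HH_y$. The Cauchy--Schwarz inequality bounds $(x_i',y_j)$ at both real places, so the congruence forces $(x_i',y_j)=(x_i,y_j)$. Thus some $\gamma\in\SO(V)$ sends $(x,y)$ to $(x',y)$. It also matches the vector products of these two $n$-tuples, so it lies in a congruence subgroup which becomes arbitrarily deep with $M$. A sufficiently deep congruence subgroup has trivial spinor norm, and so $\gamma\in\SO_0(n,1)$. Hence all intersection points are transverse and make the same nonzero contribution.
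\end{proof}

The next statement is the inner product formula of Rallis \cite{Ra,Li}, for the connected manifold $Y$. We give $Y$ volume one and use the usual admissible metric on the coefficients.

\begin{proposition}\label{rallis}
The forms $\Theta(u)$ are harmonic, and there is a constant $C\neq0$ such that
$$\langle\Theta(u),\Theta(u')\rangle=C\int_{\Sp_{2g}(\AA_f)}\langle hu,u'\rangle\,dh .$$
\end{proposition}

\begin{proof}
In the Weil representation the Casimir operators of $\SO(n,1)$ and $\Mp_{2g}(\RR)$, suitably normalized, differ by a constant. By Kuga's lemma \cite[Chapter II]{BW}, the closed forms $\Theta(u)$ are therefore eigenforms of the Laplacian, with an eigenvalue independent of $u$ and of the level. By Lemma \ref{nonzero} and \eqref{expand}, one of them is not exact. So the eigenvalue is $0$.

The pointwise inner product of $\theta(h,\varphi)$ and $\theta(h',\varphi')$ is a scalar theta series on $V^{2g}$. By strong approximation, its integral over $Y$ is its integral over $G(F)\backslash G(\AA)$. We claim that this equals its integral over $\rO(V)(F)\backslash\rO(V)(\AA)$, both for probability measures. It suffices to show that the latter integral vanishes when twisted by a non-trivial automorphic character $\chi$ which is trivial on $G(\AA)$. Unfold the twisted integral over the orbits of $x\in V^{2g}$. The space $x^\perp$ is non-degenerate of dimension at least $3$, so its orthogonal group realizes all determinants and spinor norms at the finite places. Thus $\chi$ is non-trivial on $\rO(x^\perp)(\AA)$, and every term vanishes.

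Since $m>4g+2$, Weil's convergent Siegel formula \cite{We} identifies the integral with a Siegel Eisenstein series on $\Mp_{4g}(\AA)$. Integrating against two cusp forms and unfolding, as in \cite{Ra,Li}, gives the integral over $\Sp_{2g}(\AA)$ of a product of matrix coefficients. All elements of $\cA^g$ generate the same lowest weight module at infinity, so the archimedean factor is a constant $C$. It is nonzero by Lemma \ref{nonzero}.
\end{proof}

\subsection{Vector valued forms}\label{vv}
Let $J_S\subset\Sp_{2g}(\AA_f)$ be the group of matrices whose diagonal blocks are integral, whose upper right block has entries in $\lambda_S^{-1}\widehat\cO$, and whose lower left block has entries in $\lambda_S\widehat\cO$. It is conjugate to $\Sp_{2g}(\widehat\cO)$ by a similitude. Its preimage $\widetilde J_S$ in the metaplectic group preserves the functions on $(L^\vee/\lambda_SL)^g$. At $\frp\in S$ it acts through the finite Weil representation of Section \ref{S5}. So it preserves $\cE^g_S$, and we put
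$$\cM^g_S=\mathrm{Hom}_{\widetilde J_S}(\cE^g_S,\cA^g).$$
By strong approximation this is the space of classical cusp forms of weight $\kappa$ with values in $(\cE^g_S)^*$, for the metaplectic cover of $\Delta_g=\Sp_{2g}(F)\cap J_S$. Its dual is spanned by the functionals $a_{T,\varphi}:f\mapsto a_T(f(\varphi))$.

Let $\varphi_T$ be the restriction of $\varphi$ to the set of $x$ with $q(x_i)\equiv T_{ii}$ and $(x_i,x_j)\equiv2T_{ij}$ modulo $\lambda_S\widehat\cO$. The map $\varphi\mapsto\varphi_T$ is the projection to an eigenspace of the upper unipotent subgroup of $J_S$. The transformation law under the Siegel parabolic subgroup of $\Delta_g$ reads
\begin{equation}\label{parabolic}
a_{T,\varphi}=a_{T,\varphi_T},\qquad a_{T[u],\varphi}=|\det u|\,a_{T,\varphi(\cdot\,u)}\quad(u\in\GL_g(\cO)).
\end{equation}
Indeed, the scalar in the second identity depends only on $u$, $V$ and the weight, so it can be read off from \eqref{GLcycle} and Lemma \ref{nonzero}.

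The use of the inner product formula to prove injectivity, as in the next theorem, follows \cite{Li,BF}. We give cohomology the inner product of harmonic forms.

\begin{theorem}\label{injective}
There is an injective linear map
$$\Theta_S:(\cM^g_S)^*\longrightarrow H^g(Y,\wedge^gV_\RR\otimes\CC),\qquad a_{T,\varphi}\longmapsto Z(T,\varphi).$$
Its image is orthogonal to $Z(T,\varphi')$ whenever, for some $\frp\in S$, the $K$-invariant function $\varphi'$ is a sum of tensors whose components at $\frp$ lie in $\cD^g_\frp$.
\end{theorem}

\begin{proof}
The Petersson product identifies $(\cM^g_S)^*$ with $(\cE^g_S\otimes\overline{\cA^g})^{J_S}$. Let $\Theta_S$ be the restriction of $\Theta$ to this space. Averaging \eqref{expand} over $J_S$ shows that it sends $a_{T,\varphi}$ to $Z(T,\varphi)$.

We estimate the integral in Proposition \ref{rallis}. Let $v$ be a finite place, with uniformizer $\varpi$ and residue field of order $\Nm v$. The double cosets of $J_{S,v}$ are represented by the Levi elements $h_e$ attached to $\varpi^e=\mathrm{diag}(\varpi^{e_1},\ldots,\varpi^{e_g})$, with $e_1\geq\cdots\geq e_g\geq0$. Put $|e|=\sum e_i$. If $J_{S,v}$ has volume one, the double coset has volume at most $(\Nm v)^{A|e|}$ for an absolute constant $A$. Up to a scalar of absolute value one,
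$$\omega(h_e)\varphi(x)=(\Nm v)^{-m|e|/2}\varphi(x\varpi^e).$$

If $v\notin S$ and $\varphi,\varphi'\in\CC[D_v^g]$, this gives
$$|\langle\omega(h_e)\varphi,\varphi'\rangle|\leq(\Nm v)^{-m|e|/2}\|\varphi\|_\infty\|\varphi'\|_1\leq(\Nm v)^{-m|e|/2}|D_v|\,\|\varphi\|\,\|\varphi'\| .$$
If $v=\frp\in S$, $\varphi\in\cG^g_\frp$ and $e\neq0$, then $\varphi(x\varpi^e)=0$ for all $x\in L_\frp^g$, since $\varphi$ vanishes when its first argument lies in $\frp L_\frp$. So the translates of $\cG^g_\frp$ by elements outside $J_{S,\frp}$ are orthogonal to all of $\CC[U_\frp^g]$. In particular every translate of $\cG^g_\frp$ is orthogonal to $\cD^g_\frp$. With \eqref{expand} and Proposition \ref{rallis}, this proves the orthogonality assertion.

Since $\cA^g$ is unitary, the same estimates show that for $u\in(\cM^g_S)^*$,
$$\left|\int\langle hu,u\rangle\,dh-\|u\|^2\right|\leq\left(\prod_{v\notin S}\Big(1+|D_v|\sum_{e\neq0}(\Nm v)^{(A-m/2)|e|}\Big)-1\right)\|u\|^2 .$$
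As $|D|$ is bounded, the factor on the right tends to $0$ when $m\to\infty$. Hence $\Theta_S$ is injective for large $m$.
\end{proof}

\section{Modular forms of large weight}\label{S7}

We fix $S$, and we show that $\cM^g_S$ contains enough forms when $m$ is large.

\subsection{Sheaves of cusp forms}\label{sheaves}
Let $\frH_g$ be the product of two Siegel upper half spaces of genus $g$, and let $\widetilde\Delta_g$ be the metaplectic cover of $\Delta_g$. There are only finitely many forms $D$, and $p$ is fixed. So there is a normal subgroup $\Delta'\subset\widetilde\Delta_g$, independent of $m$, which acts trivially on $\cE^g_S$ and maps isomorphically onto a neat principal congruence subgroup.

Let $X=\Delta'\backslash\frH_g$, let $X^*$ be its Baily--Borel compactification \cite{BB}, and let $\cF_m$ be the coherent sheaf of scalar cusp forms of weight $\kappa$ on $X^*$. There are an integer $w$ and an ample invertible sheaf $\mathcal L$ such that $\cF_{m+w}=\cF_m\otimes\mathcal L$. Thus the $\cF_m$ are twists of finitely many sheaves, and Serre's vanishing theorem applies as $m\to\infty$. We shall apply it to each scalar component of a vector valued form, and then average over $\widetilde\Delta_g/\Delta'$. For this reason the growth of $\dim\cE^g_S$ with $m$ plays no role.

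\begin{proposition}\label{cusp}
Fix a finite set of totally positive definite matrices, and one more such matrix $T_0$. For large $m$ and every linear form $\alpha$ on $\cE^g_S$, there is $f\in\cM^g_S$ such that
$$a_{T,\varphi}(f)=\sum_{\substack{u\in\GL_g(\cO)\\T_0[u]=T}}|\det u|\,\alpha\big(\varphi(\cdot\,u)_{T_0}\big)$$
for all $T$ in the given set and all $\varphi\in\cE^g_S$.
\end{proposition}

\begin{proof}
The right hand side, taken for all $T$, defines a convergent Fourier series satisfying \eqref{parabolic}. This is a germ of a vector valued cusp form at the standard zero-dimensional cusp of $X^*$. It extends equivariantly to the conjugates of that cusp under $\Delta_g$. Let $\frm$ be the ideal sheaf of this finite set of points.

The Fourier indices of a germ in $\frm$ are nonzero positive semidefinite elements of a fixed lattice. So for some $e$ independent of $m$, the germs in $\frm^e\cF_m$ have vanishing coefficients at all the given $T$. For large $m$ we have $H^1(X^*,\frm^e\cF_m)=0$, so every section of $\cF_m/\frm^e\cF_m$ lifts to a cusp form. Averaging gives $f$.
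\end{proof}

\subsection{Restriction to the diagonal}
Restriction to the block diagonal $\frH_1\times\frH_1\subset\frH_2$, composed with the transpose of $\iota$, gives a map
$$\res:\cM^2_S\longrightarrow\cM^1_S\otimes\cM^1_S .$$
It is a version of Witt's operator \cite{Wi}. On Fourier coefficients it is given by
\begin{equation}\label{rescoef}
(a_{t,\varphi}\otimes a_{t',\varphi'})\circ\res=\sum_ba_{T,\iota(\varphi\otimes\varphi')},\qquad T=\begin{pmatrix}t&b\\b&t'\end{pmatrix}.
\end{equation}
Let $\cM^1_S(B)$ be the space of $f\in\cM^1_S$ whose coefficients vanish at all $t$ with $\Nm t\leq B$.

\begin{proposition}\label{extension}
There is a constant $B$, independent of $m$, such that for large $m$ and all $f\in\cM^1_S(B)$ the tensor $f\otimes f$ lies in the image of $\res$.
\end{proposition}

\begin{proof}
Let $\Sigma\subset\Delta_2$ be generated by $\Delta_1\times\Delta_1$ and the exchange of the two variables. We first show that an element of $\Delta_2$ which maps some point of the diagonal into the diagonal lies in $\Sigma$. After conjugation we may assume that $\Delta_2=\Sp_4(\cO)$. A point of $\frH_2$ gives a complex structure and a Euclidean metric on $\cO^4\otimes\RR$. A translate of the diagonal through this point gives an orthogonal splitting of $\cO^4$ into two $\cO$-modules of rank two which span complex subspaces. The decomposition of a Euclidean lattice into indecomposable summands is unique, so the projectors of two such splittings commute. Their products are $\cO$-linear and complex linear projectors, hence of even rank over $\cO$. So the two splittings coincide, as required.

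The translates of the diagonal therefore define a smooth closed subvariety $X_0\subset X$. Its components are products of two Hilbert modular surfaces. By \eqref{parabolic}, the symmetric tensor $f\otimes f$ has the correct transformation law under the exchange of variables, and hence under $\Sigma$. The map $\iota$ is injective and equivariant, so it has an equivariant left inverse. Using it, we regard $f\otimes f$ as a form for $\Sigma$ with values in $(\cE^2_S)^*$. It then extends to a $\widetilde\Delta_2$-equivariant section on $X_0$. By \S\ref{sheaves}, it suffices to extend each scalar component of this section to a cusp form on $X$.

Let $\pi:X_0^*\to X^*$ be the morphism of Baily--Borel compactifications. Let $\cF'_m$ be the sheaf of modular forms of weight $\kappa$ in each variable on $X_0^*$, and let $I$ be the ideal sheaf of the boundary of $X_0^*$. The restriction map $\rho:\cF_m\to\pi_*\cF_m'$ is surjective over $X$, so its cokernel is killed by a power of the ideal of the boundary of $X^*$. By the Nullstellensatz there is an $e$ such that $\pi_*(I^e\cF_m')\subset\operatorname{im}\rho$. Up to twists there are only finitely many maps $\rho$, so we may take $e$ independent of $m$. For large $m$ we have $H^1(X^*,\ker\rho)=0$. Then every global section of $I^e\cF_m'$ extends to a cusp form on $X$.

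It remains to choose $B$. The group $\Delta_1$ has a single cusp. So the components of $f\in\cM^1_S(B)$ have vanishing coefficients for $\Nm t\leq B$ at every cusp of the Hilbert modular surface. On a toroidal resolution they vanish along each exceptional curve to an order which tends to infinity with $B$. By the theorem on formal functions, for $B$ large they lie at each cusp in the product of the $e$-th power of the maximal ideal with the sheaf of modular forms. Again only finitely many sheaves are involved up to twist, so $B$ is independent of $m$. The components of $f\otimes f$ are then sections of $I^e\cF_m'$.
\end{proof}

\section{The obstruction to deformation}\label{S8}

\subsection{Proof of Theorem \ref{cup}}
By Proposition \ref{generation} we may write $c_i=\sum_S\Theta_S(u_{i,S})$ with $u_{i,S}\in(\cM^1_S)^*$. If the $c_i$ are real, we take each $u_{i,S}$ to be a sum of functionals $a_{t,\varphi}$ with $\varphi$ real. Suppose that some $c_i$ is nonzero. Choose $S$ maximal for inclusion such that some $u_{i,S}$ is nonzero, and put $u_i=u_{i,S}$. We shall reach a contradiction in four steps.

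\medskip
\noindent{\it Step 1: passage to modular forms.}
Expand $\sum_ic_i\wedge c_i$ by Lemma \ref{product}, and project it to the image of $\Theta_S$ in degree two. If $S'\neq S$ occurs in the $c_i$, there is a prime $\frp\in S\smallsetminus S'$. The functions in $\cE^1_{S'}$ are constant on $U_\frp$. So their tensor products with functions in any $\cE^1_{S''}$, in either order, have components at $\frp$ in $\cD^2_\frp$. By Theorem \ref{injective} these terms project to zero. For the same reason, if $\Phi\in\cE^1_S\otimes\cE^1_S$, then $Z(T,\Phi)$ projects to $Z(T,\iota\Phi)$. The injectivity of $\Theta_S$ and \eqref{rescoef} now give
\begin{equation}\label{relation}
\sum_i(u_i\otimes u_i)\circ\res=0\quad\text{on }\cM^2_S .
\end{equation}

\medskip
\noindent{\it Step 2: reduction to hypersurfaces of bounded norm.}
By \eqref{relation} and Proposition \ref{extension}, we have $\sum_iu_i(f)^2=0$ for all $f\in\cM^1_S(B)$. We claim that each $u_i$ vanishes on $\cM^1_S(B)$. This is clear if $j=1$. In the real case we use the antilinear involution of $\cM^1_S$ given by $f^*(\varphi)(\tau)=\overline{f(\bar\varphi)(-\bar\tau)}$. It preserves $\cM^1_S(B)$, which is therefore spanned by forms with $f^*=f$. On these forms the $u_i$ take real values, and the claim follows.

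The indices $t$ of elements of $\cM^1_S$ lie in a fractional ideal independent of $m$. Fix representatives, modulo squares of units, for its totally positive elements of norm at most $B$. By the claim and \eqref{parabolic}, we can write
$$u_i=\sum_{t\in\cT}a_{t,\varphi_{i,t}},\qquad\varphi_{i,t}=(\varphi_{i,t})_t\in\cE^1_S,$$
where $\cT$ is a subset of this fixed finite set. In the real case we may take the $\varphi_{i,t}$ real. We may assume that for each $t\in\cT$ some $\varphi_{i,t}$ is nonzero. The set $\cT$ is not empty.

\medskip
\noindent{\it Step 3: an extremal intersection.}
We choose $t_0\in\cT$ and a totally positive definite matrix $T_0=\left(\begin{smallmatrix}t_0&b\\b&t_0\end{smallmatrix}\right)$ with the following property:
\begin{equation}\label{extremal}
\text{if $y,z\in\cO$ are both nonzero, then }t_0y^2+2byz+t_0z^2\notin\cT .
\end{equation}

Suppose first that some element of $\cT$ is integral at $2$. This is always so when $m$ is even. Let $t_0$ have the largest norm among these elements, and put $b=0$. Then $t_0(y^2+z^2)$ is integral at $2$, and $\Nm(y^2+z^2)\geq4|\Nm(yz)|>1$. So \eqref{extremal} holds.

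Suppose now that no element of $\cT$ is integral at $2$, so that $m$ is odd. Let $t_0\in\cT$ have the largest norm. Write $t_0=s/d$ in lowest terms, with $d\in\{4,12\}$ and $s\in\cO$ totally positive. The description of $D_2$ shows that $s$ is congruent modulo $4$ to the product of $-\eps d/4$ and the square of a unit. Hence $\Nm s\equiv3\pmod4$. Since $3$ and $7$ are inert, we get $\Nm s\geq11$.

The unit $\eps$ has order three modulo $2$, and $|\sigma_1(\eps^3)/\sigma_2(\eps^3)|=\eps^6$. So $s$ has an associate $s'$ with
$$s'\equiv1\pmod2,\qquad\eps^{-3}\leq|\sigma_1(s')/\sigma_2(s')|\leq\eps^3 .$$
The smaller of the two numbers $|\sigma_i(s')|$ is at least $(11/\eps^3)^{1/2}>1.61$, and the larger is at least $\sqrt{11}>3.31$. Put $b=t_0/s'$, which is a unit divided by $d$. Then $T_0$ is totally positive definite, and for $yz\neq0$,
$$\Nm\Big(y^2+\frac{2yz}{s'}+z^2\Big)\geq4|\Nm(yz)|\Big(1-\frac1{1.61}\Big)\Big(1-\frac1{3.31}\Big)>1 .$$
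So \eqref{extremal} holds in this case too.

Put $\Phi=\sum_i\varphi_{i,t_0}\otimes\varphi_{i,t_0}$. It is nonzero, because the $\varphi_{i,t_0}$ are real or $j=1$. By \eqref{rescoef}, the left side of \eqref{relation} is a sum of functionals attached to matrices $T$ with diagonal entries in $\cT$. These matrices, and $T_0$, lie in a finite set independent of $m$. Evaluate \eqref{relation} on the form given by Proposition \ref{cusp}.

If both diagonal entries of $T_0[u]$ lie in $\cT$, then $u$ is monomial by \eqref{extremal}. Its nonzero entries are $\pm1$, since distinct elements of $\cT$ are inequivalent modulo squares of units. The function $\Phi$ is symmetric and even in each variable. So each of these eight matrices $u$ contributes $\alpha((\iota\Phi)_{T_0})$. As $\alpha$ is arbitrary, $(\iota\Phi)_{T_0}=0$. By \eqref{iota} we conclude that
\begin{equation}\label{upper}
\|\Phi_{T_0}\|^2\leq48p^{-13}\|\Phi\|^2 .
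\end{equation}

\medskip
\noindent{\it Step 4: the intersection is large.}
The functions $\varphi_{i,t_0}$ are supported on the set of $\mu\in L^\vee/\lambda_SL$ with $q(\mu)\equiv t_0$ and $\mu_\frp\neq0$ for $\frp\in S$. Define the {\it type} of such a $\mu$ to be the $K$-orbit of its component in $D$ together with, for each $\frp\in S$, the set of summands of \eqref{blocks} in which $\mu_\frp$ has a nonzero component. There are at most $9|D|$ types, and each is stable under $K$.

Let $\mu$ and $\nu$ have the same type. We claim that $(\mu,k\nu)\equiv2b$ modulo $\lambda_S\widehat\cO$ for a proportion at least $1/(4p^2|D|)$ of the elements $k\in K$. The condition is local, and we check it place by place.
\begin{itemize}
\item At $\frp\in S$ the proportion is at least $1/(2p)$, by Lemma \ref{mixing}(2).
\item Let $v\mid\delta$. If $\mu_v=0$, then $t_0$ and $b$ are integral at $v$, and the condition always holds. Otherwise the orbit of $\nu_v$ is the set of all nonzero vectors of norm $q(\mu_v)$. As $\dim D_v\geq8$, the pairing with $\mu_v$ takes every value in $\delta^{-1}\cO_v/\cO_v$ on this set. So the proportion is at least $1/|D_v|$.
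\item At $2$ we have $(\mu,k\nu)\equiv(\mu,\mu)\equiv2t_0$. This is congruent to $2b$: in the first case of Step 3 both are integral, and in the second $s'\equiv1\pmod 2$.
\item At the other places both sides are integral.
\end{itemize}
This proves the claim.

Regard $\Phi$ as a matrix, with blocks $\Phi_{\beta\beta'}$ indexed by pairs of types. It is positive semidefinite or of rank one, so $\|\Phi_{\beta\beta'}\|^2\leq\|\Phi_{\beta\beta}\|\,\|\Phi_{\beta'\beta'}\|$. Hence $\|\Phi\|^2\leq9|D|\sum_\beta\|\Phi_{\beta\beta}\|^2$. Since $\Phi(\mu,k\nu)=\Phi(\mu,\nu)$, the claim gives
$$\|\Phi_{T_0}\|^2\geq\frac1{4p^2|D|}\sum_\beta\|\Phi_{\beta\beta}\|^2\geq\frac{\|\Phi\|^2}{36p^2|D|^2}.$$
Together with \eqref{upper} this contradicts \eqref{plarge}. \qed

\subsection{Proof of Theorem \ref{main}}
Let $\frg$ be the Lie algebra of one of the groups in (1). We use the Kuranishi description of the space of flat connections on $Y$, see \cite{GM}. There is a germ of an analytic map $H^1(Y,\frg)\to H^2(Y,\frg)$ of the form $c\mapsto\frac12[c,c]+O(|c|^3)$, whose zeros parametrize, up to conjugacy, all representations close to the inclusion. If $[c,c]\neq0$ for all $c\neq0$, then $0$ is an isolated zero, and $\Gamma$ is locally rigid.

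We have $H^1(Y,\wedge^2V_\RR)=0$ by the theorem of Calabi and Weil. With Corollary \ref{even} this gives $H^1(Y,\mathfrak{sl}(n+1,\RR))=0$, which settles the projective case.

Let $\KK$ be $\RR$, $\CC$ or the quaternions. Consider the unitary group of the orthogonal sum of $V_\RR\otimes\KK$ and a definite hermitian space $W$ over $\KK$. This covers $\rO(N,1)$, $\rU(N,1)$, $\Sp(N,1)$ and $\rO(n,N)$. As a $\Gamma$-module,
$$\frg=\wedge^2V_\RR\oplus(\Sym^2V_\RR\otimes\operatorname{Im}\KK)\oplus(V_\RR\otimes W)\oplus\mathfrak u(W).$$
So $H^1(Y,\frg)=H^1(Y,V_\RR)\otimes W$. Write $c=\sum_ic_i\otimes w_i$, where $(w_i)$ is an orthonormal basis of $W$ over $\RR$. The component of $[c,c]$ in $H^2(Y,\wedge^2V_\RR)$ is a nonzero multiple of $\sum_ic_i\wedge c_i$. By Theorem \ref{cup} it vanishes only for $c=0$.

For $\rO(n+2,\CC)$ we have $\frg=(\wedge^2V_\RR\oplus V_\RR)\otimes\CC$, and we use the case $j=1$ of Theorem \ref{cup}. This proves (1).

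For (2), take $S=\{\frp_1\}$. Consider the functions on $U_{\frp_1}$ which are supported on $q=1$, have sum zero, and depend only on the norms in $\FF_{p^{r_1}}$ and $\FF_{p^{k_1}}$ of the two components in \eqref{blocks}. They form a space of dimension $p^{r_1+k_1-1}-1$. Their tensor products with the delta function at $0\in D$ are elements $\varphi\in\cE^1_S$ with $\varphi_1=\varphi$. By Proposition \ref{cusp} with $g=1$ and $T_0=1$, the map $\varphi\mapsto a_{1,\varphi}$ is injective on this space. By Theorem \ref{injective}, so is $\varphi\mapsto Z(1,\varphi)$. Since $p\geq41$ and $r_1\geq(m-30)/3$, its dimension exceeds $2^n$ for large $n$. \qed

\subsection{More applications}
Let $n\geq n_0$ be even. The group $\Gamma$ is torsion free and cocompact in $\SO_0(n,1)$. So it acts freely, properly and cocompactly on $\SO(n,2)/\rU(n/2,1)$. The argument above uses only the Lie algebra, so it gives local rigidity in $\SO(n,2)$. This proves Corollary \ref{CK}.

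Johnson and Millson \cite{JM} showed that spaces of representations of hyperbolic lattices can be singular at the inclusion. In our examples the underlying variety is smooth there, and the scheme is not.

\begin{corollary}
For $n\geq n_0$, the scheme $\mathrm{Hom}(\Gamma,\rO(n+2,\CC))$ is not reduced at the inclusion.
\end{corollary}

\begin{proof}
By Theorem \ref{main}(1), near the inclusion its underlying variety is a single conjugacy class. By Theorem \ref{main}(2), the dimension of its Zariski tangent space exceeds that of this class by at least $2^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} J. Arthur, {\it The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem{BB} W. Baily and A. Borel, Compactification of arithmetic quotients of bounded symmetric domains, {\it Ann. of Math.} 84 (1966).

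\bibitem{BMM} N. Bergeron, J. Millson and C. Moeglin, Hodge type theorems for arithmetic manifolds associated to orthogonal groups, {\it Int. Math. Res. Not.} (2017), no. 15.

\bibitem{BW} A. Borel and N. Wallach, {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{BF} J. H. Bruinier and J. Funke, On the injectivity of the Kudla--Millson lift and surjectivity of the Borcherds lift, in {\it Moonshine: the first quarter century and beyond}, Cambridge Univ. Press, 2010.

\bibitem{CLT} D. Cooper, D. Long and M. Thistlethwaite, Flexing closed hyperbolic manifolds, {\it Geom. Topol.} 11 (2007).

\bibitem{FP} S. Francaviglia and J. Porti, Rigidity of representations in $\SO(4,1)$ for Dehn fillings on 2-bridge knots, {\it Pacific J. Math.} 238 (2008).

\bibitem{FM} J. Funke and J. Millson, Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms, {\it Amer. J. Math.} 128 (2006).

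\bibitem{GM} W. Goldman and J. Millson, The homotopy invariance of the Kuranishi space, {\it Illinois J. Math.} 34 (1990).

\bibitem{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran, Abelianisation of orthogonal groups and the fundamental group of modular varieties, {\it J. Algebra} 322 (2009).

\bibitem{GH} S. Gurevich and R. Howe, Small representations of finite classical groups, in {\it Representation theory, number theory, and invariant theory}, Progr. Math. 323, Birkh\"auser, 2017.

\bibitem{HP} M. Heusener and J. Porti, Infinitesimal projective rigidity under Dehn filling, {\it Geom. Topol.} 15 (2011).

\bibitem{JM} D. Johnson and J. Millson, Deformation spaces associated to compact hyperbolic manifolds, in {\it Discrete groups in geometry and analysis}, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem{Kap} M. Kapovich, Deformations of representations of discrete subgroups of $\SO(3,1)$, {\it Math. Ann.} 299 (1994).

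\bibitem{Kas} F. Kassel, Deformation of proper actions on reductive homogeneous spaces, {\it Math. Ann.} 353 (2012).

\bibitem{Ko89} T. Kobayashi, Proper action on a homogeneous space of reductive type, {\it Math. Ann.} 285 (1989).

\bibitem{Ko98} T. Kobayashi, Deformation of compact Clifford--Klein forms of indefinite-Riemannian homogeneous manifolds, {\it Math. Ann.} 310 (1998).

\bibitem{KM} S. Kudla and J. Millson, Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables, {\it Publ. Math. IH\'ES} 71 (1990).

\bibitem{Li} J.-S. Li, Non-vanishing theorems for the cohomology of certain arithmetic quotients, {\it J. Reine Angew. Math.} 428 (1992).

\bibitem{MR} J. Millson and M. S. Raghunathan, Geometric construction of cohomology for arithmetic groups I, {\it Proc. Indian Acad. Sci. Math. Sci.} 90 (1981).

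\bibitem{MW} C. Moeglin and J.-L. Waldspurger, {\it Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, Birkh\"auser, 2016.

\bibitem{Ra} S. Rallis, Injectivity properties of liftings associated to Weil representations, {\it Compositio Math.} 52 (1984).

\bibitem{Sc} K. Scannell, Local rigidity of hyperbolic 3-manifolds after Dehn surgery, {\it Duke Math. J.} 114 (2002).

\bibitem{We} A. Weil, Sur la formule de Siegel dans la th\'eorie des groupes classiques, {\it Acta Math.} 113 (1965).

\bibitem{Wi} E. Witt, Eine Identit\"at zwischen Modulformen zweiten Grades, {\it Abh. Math. Sem. Hansischen Univ.} 14 (1941).

\end{thebibliography}

\end{document}
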